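\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\IC}{\mathbf{C}}
\newcommand{\IR}{\mathbf{R}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\IT}{\mathbf{T}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\Op}{\mathcal{O}_p}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\li}{\mathfrak{i}}
\newcommand{\Acris}{A_{\rm cris}}
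\newcommand{\Bcris}{B_{\rm cris}}
\newcommand{\BdR}{B_{\rm dR}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
\title[Tate-Voloch for Arbitrary Reduction]{The Tate-Voloch Problem for Special Points of Arbitrary Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Habegger and Qiu proved that the ordinary CM points outside a subvariety $X$ of $Y(1)^n$, or of a Siegel moduli space, keep a positive $p$-adic distance from $X$. This fails for general CM points, since they can accumulate at a point of $X$. We prove that accumulation is the only obstruction, on every Shimura variety of abelian type and for every prime $p$. A special point that is close to $X$, but not on it, is close to such an accumulation point. If $X$ is defined over $\Qpbar$, then the two distances are polynomially related. No assumption is made on the reduction or on the conductor of the special point.
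\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $p$ is a prime. Tate and Voloch \cite{TV} conjectured that the torsion points of a semi-abelian variety which lie outside a given subvariety keep a positive $p$-adic distance from it. They settled the case of tori, and Scanlon \cite{Scanlon} that of semi-abelian varieties over $\Qpbar$. Habegger \cite{Habegger} proved the modular counterpart for the ordinary CM points of $Y(1)^n$. Qiu \cite{Qiu} extended it to the ordinary CM points of a product of Siegel moduli spaces, for subvarieties over a finite extension of the completed maximal unramified extension of $\IQ_p$. Voloch's survey \cite{Voloch} gives an account of these results.

Habegger also showed that the word ``ordinary'' cannot simply be deleted, because singular moduli with supersingular reduction can converge to a point. Their closure was later described by Herrero, Menares, and Rivera-Letelier \cite{HMR}. Our aim is a theorem that covers all special points and takes this phenomenon into account.

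Let $\IC_p$ be the completion of $\Qpbar$, with absolute value $|\cdot|$ and ring of integers $\Op$. We fix a field isomorphism $\IC\cong\IC_p$. Let $S$ be a connected component of a Shimura variety of abelian type and of arbitrary level. Examples are $Y(1)^n$ and the Siegel moduli spaces. We embed $S$ in a projective space over $\Qbar$. For $x,y\in S(\IC_p)$ and $Y\subset S(\IC_p)$ we set
\[
d(x,y)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\max_i|x_i|\,\max_j|y_j|}
\quad\text{and}\quad
\dist(x,Y)=\inf_{y\in Y}d(x,y),
\]
with the convention $\dist(x,\emptyset)=1$. The special points stay away from the boundary of $S$, so the choice of embedding affects only the constants below. By the \L ojasiewicz inequality, or by Lemma \ref{lem:lift}, Theorem \ref{thm:main} is also unaffected if the distance to a subvariety is measured by its equations, as in \cite{Habegger,Qiu}.

For a closed subvariety $X\subset S$ over $\IC_p$, not necessarily irreducible, we define
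\[
\partial X=\{y\in X(\IC_p);\ y\text{ is a $p$-adic limit of special points outside }X\}.
\]
There is clearly no lower bound for the distance to $X$ near a point of $\partial X$.

\begin{theorem}\label{thm:main}
Let $X$ be a closed subvariety of $S$ over $\IC_p$.
\begin{enumerate}
\item[(i)] For each $\eta>0$ there is $\epsilon>0$ such that every special point $x\notin X(\IC_p)$ with $\dist(x,\partial X)\ge\eta$ satisfies $\dist(x,X)\ge\epsilon$.
\item[(ii)] If $X$ is defined over $\Qpbar$, then there are $c,\lambda>0$ such that every special point $x\notin X(\IC_p)$ satisfies
\[
\dist(x,X)\ge c\,\dist(x,\partial X)^{\lambda}.
\]
\end{enumerate}
\end{theorem}

The theorem determines the subvarieties for which the Tate-Voloch property holds without a condition on the reduction. It also contains the results of Habegger and Qiu.

\begin{corollary}\label{cor:main}
Let $X$ be a closed subvariety of $S$ over $\IC_p$.
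\begin{enumerate}
\item[(i)] The function $\dist(\cdot,X)$ has a positive lower bound on the set of all special points outside $X$ if and only if $\partial X=\emptyset$.
\item[(ii)] If $S$ is a product of Siegel moduli spaces, then it always has a positive lower bound on the set of ordinary CM points outside $X$.
\end{enumerate}
\end{corollary}

Part (i) of the theorem would be formal if the special points had compact closure. But they meet infinitely many residue discs, and within a single disc their degree over $\IQ_p$ grows with the power of $p$ in the conductor. So a sequence of special points can approach $X$ without having any accumulation point.

The most delicate case is that of a special subvariety. Here we obtain the best possible exponent. Let $\Ag$ denote the moduli space of principally polarized abelian varieties of dimension $g$ with a fixed full level structure $\ell\ge3$ prime to $p$.

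\begin{theorem}\label{thm:special}
Let $X\subset\Ag$ be a special subvariety. There is $c>0$ such that for every CM point $x$ of $\Ag$ there is a CM point $y$ of $X$ with $d(x,y)\le c\,\dist(x,X)$.
\end{theorem}

The first half of our argument follows the plan of \cite{Habegger}, which in turn is modeled on Scanlon's. Class field theory shows that Galois conjugates of a special point are Hecke translates of it, and this restricts the subvarieties that special points can approach. In place of the theorems of Pila used in \cite{Habegger} we use a monodromy argument in the spirit of Edixhoven and Yafaev \cite{EY}. We handle limits with ultrafilters, as Corpet \cite{Corpet} did for semi-abelian varieties.

In the second half, Serre-Tate coordinates are no longer available. Our substitute is Proposition \ref{prop:periods}, which rests on the following observation. The periods of the Frobenius invariant tensors of a given shape, on all CM abelian varieties of dimension $g$, lie in finitely many finite-dimensional $\IQ_p$-subspaces of $\Bcris$. This gives an estimate that is uniform in the conductor and in the residue disc. We then move a special point onto a nearby special subvariety by deforming its Hodge filtration. This step uses the generalization of Tate's isogeny theorem due to Kisin, Madapusi Pera, and Shin \cite{KMS}.

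The next proposition shows two ways in which Theorem \ref{thm:main}(ii) cannot be improved.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item[(i)] No exponent $\lambda$ works for all curves in $Y(1)^2$.
\item[(ii)] Let $\psi$ be a positive function on the set of singular moduli. There is $y\in\Qpbar$ with $0<|x-y|<\psi(x)$ for infinitely many singular moduli $x$.
\end{enumerate}
\end{proposition}

Habegger asked whether $\dist(x,X)$ is always bounded from below by a negative power of the discriminant of $x$. By (ii) the answer is negative for general $X$ over $\Qpbar$. We do not settle his question for $X$ over a number field. We also leave open whether Theorem \ref{thm:main}(ii) holds for all $X$ over $\IC_p$, and whether Theorem \ref{thm:main} holds beyond abelian type. Our proof of Theorem \ref{thm:main} is not effective.

Section \ref{sec:galois} constructs the Galois elements and Section \ref{sec:hecke} studies Hecke translates. We combine the two in Section \ref{sec:limits}. Section \ref{sec:review} collects facts on crystalline deformation theory, and Section \ref{sec:periods} contains the period estimate. We prove Theorem \ref{thm:special} in Section \ref{sec:special} and Theorem \ref{thm:main} in Section \ref{sec:general}. The appendix proves Proposition \ref{prop:sharp}.

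\section{Galois Conjugates of Special Points}\label{sec:galois}

We fix a non-principal ultrafilter on the positive integers. When applied to sequences indexed by $n$, the words \emph{almost all}, \emph{limit}, and \emph{convergent} refer to this ultrafilter.

In this section and the next, $(G,\fX)$ is a Shimura datum with $G$ adjoint, and $K=K_pK^p\subset G(\mathbf{A}_f)$ is a neat compact open subgroup. We equip
\[
\Sh=G(\IQ)\backslash\fX\times G(\mathbf{A}_f)/K
\]
with its canonical model \cite{DeligneCorvallis}. For $g\in G(\IQ_p)$ the Hecke correspondence $T_g$ sends $[h,a]$ to the finite set $\{[h,a\kappa g];\ \kappa\in K_p\}$. It is defined over the reflex field and depends only on $K_pgK_p$. We regard $G$ as a closed subgroup of ${\rm SL}(\fg)$, where $\fg=\Lie G$, and write $\|\cdot\|$ for the operator norm attached to a lattice in $\fg\otimes\IQ_p$.

The maximal tori of $G_{\IQ_p}$ fall into finitely many $G(\IQ_p)$-conjugacy classes. So there is a finite Galois extension $F/\IQ_p$ that splits all of them and contains the reflex field. Let $\mathcal{W}_F$ be its Weil group and $b:\mathcal{W}_F\to F^\times$ the reciprocity map, which is surjective.

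\begin{lemma}\label{lem:reciprocity}
To each special point $x\in\Sh$ one can attach a homomorphism $r_x:{\rm Res}_{F/\IQ_p}\mathbf{G}_m\to G_{\IQ_p}$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\sigma\in\mathcal{W}_F$ and $g=r_x(b(\sigma))$. Then $\sigma x\in T_g(x)$, and $\sigma x=x$ if $g\in K_p$.
\item[(ii)] The $r_x$ fall into finitely many $G(\IQ_p)$-conjugacy classes.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=[h,a]$, where $h$ factors through a maximal $\IQ$-torus. The cocharacter $\mu$ attached to $h$ is defined over $F$, since $F$ splits this torus. With the appropriate sign convention for $b$, the definition of the canonical model gives $\sigma x=[h,N_{F/\IQ_p}(\mu(b(\sigma)))a]$. So $r_x=a_p^{-1}(N_{F/\IQ_p}\circ\mu)a_p$ satisfies (i). Part (ii) holds because a maximal torus has only finitely many cocharacters in the geometric conjugacy class determined by $\fX$.
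\end{proof}

\begin{proposition}\label{prop:galois}
Let $(x_n)$ be a sequence of special points of $\Sh$ and let $B\subset G(\IQ_p)$ be bounded. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] Almost all $x_n$ are defined over a common finite extension of $F$.
\item[(ii)] There are $g\in G(\IQ_p)\smallsetminus B$ and $\sigma_n\in\mathcal{W}_F$ with $\sigma_nx_n\in T_g(x_n)$ for almost all $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that all $r_n=r_{x_n}$ are conjugate to a single homomorphism $r$. The limits of the convergent sequences $(r_n(b_n))$ with $b_n\in F^\times$ form a subgroup $\Delta$ of $G(\IQ_p)$. If $\Delta\not\subset B$, then (ii) holds because $K_p$ is open. So we assume that $\Delta$ is bounded and prove (i).

Consider the differentials $dr_n:F\to\End(\fg\otimes\IQ_p)$. The eigenvalues of $dr_n(\beta)$ have absolute value at most $|\beta|$, and $r_n(\exp\beta)=\exp(dr_n(\beta))$ if $|\beta|\le|p|^2$.

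Suppose that $\lim\|dr_n\|=\infty$. Then there are $\beta_n\to0$ with $\|dr_n(\beta_n)\|=1$, and $N=\lim dr_n(\beta_n)$ is non-zero and nilpotent. Let $t\in\IQ_p$. A fixed power of the bounded sequence $t\,dr_n(\beta_n)$ tends to $0$, so we may pass to the limit in the exponential series. This gives $\exp(tN)=\lim r_n(\exp(t\beta_n))\in\Delta$. These elements form an unbounded set, a contradiction.

Hence the $dr_n$ converge, and there is an open subgroup $O\subset F^\times$ with $r_n(O)\subset K_p$ for almost all $n$. Let $\varpi$ be a uniformizer of $F$. A connected matrix group in characteristic $0$ lies in the unital algebra generated by its Lie algebra. So $r(\varpi)$ is a polynomial in finitely many values of $dr$, and $r_n(\varpi)$ is the same polynomial in the corresponding values of $dr_n$. Thus $r_n(\varpi)$ converges to some $g\in\Delta$. As $\Delta$ is bounded, $g^m\in K_p$ for some $m\ge1$. So almost all $r_n$ map the open subgroup $O\varpi^{m\IZ}$, which has finite index in $F^\times$, into $K_p$. Now (i) follows from Lemma \ref{lem:reciprocity}(i).
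\end{proof}

\section{Subvarieties Conjugate to a Hecke Translate}\label{sec:hecke}

Let $Z\subset\Sh$ be an irreducible closed subvariety. It lies in a component $\Gamma\backslash\fX^+$, which is the image of some $\fX^+\times\{a\}$. Here $\Gamma=G(\IQ)^+\cap aKa^{-1}$. Let $\cZ\subset\fX^+$ be an irreducible analytic component of the preimage of $Z$. The decomposition $G=\prod G_i$ into $\IQ$-simple factors induces a decomposition $\fX^+=\prod\fX_i^+$.

We call $G_i$ a \emph{full} factor for $Z$ if $\cZ$ is stable under $G_i(\IR)^+$, and a \emph{constant} factor if $\cZ$ projects to a point of $\fX_i^+$. As usual, $Z$ is Hodge generic if it lies in no proper special subvariety of $\Gamma\backslash\fX^+$. The group $\Gal(\Qpbar/F)$ acts on $\IC_p$ by continuity, and hence on the subvarieties of $\Sh$.

\begin{proposition}\label{prop:hecke}
Suppose that $Z$ is Hodge generic and has neither full nor constant factors. Then the set
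\[
\{g\in G(\IQ_p);\ \sigma Z\subset T_g(Z)\text{ for some }\sigma\in\Gal(\Qpbar/F)\}
\]
is bounded.
\end{proposition}
\begin{proof}
Let $\Theta$ be the stabilizer of $\cZ$ in $G(\IQ)$ and put $\Gamma_Z=\Theta\cap\Gamma$. The connected algebraic monodromy group of the smooth locus of $Z$ is normal in $G$ by Andr\'e's Theorem 1 \cite{Andre}. Any factor that it omits is constant, see Proposition 3.7 \cite{MoonenLin}. So $\Gamma_Z$ is Zariski dense in $G$.

We first show that $[\Theta:\Gamma_Z]$ is finite. The stabilizer of $\cZ$ in $G(\IR)^+$ is closed. Its Lie algebra is normalized by $\Gamma_Z$ and is therefore an ideal. Suppose that the stabilizer contains a non-compact simple factor $N$ of some $G_i(\IR)^+$. The preimage $\Gamma\cZ$ of $Z$ is closed, and it is stable under $N$ and under $\Gamma\cap G_i(\IR)$. The latter group is an irreducible lattice, so the two generate a dense subgroup of $G_i(\IR)^+$ modulo its compact factors. Then $G_i$ is full, contrary to our hypothesis. It follows that $\Theta$ acts properly discontinuously on $\fX^+$.

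A very general point of $\cZ$ has Mumford-Tate group $G$, so its stabilizer in $G(\IQ)$ is trivial. It thus has an open neighborhood $U$ in $\cZ$ whose $\Theta$-translates are disjoint. If $\gamma\in\Gamma\smallsetminus\Gamma_Z$, then $\cZ\cap\gamma\cZ$ has measure zero in $\cZ$. Hence $\Gamma_Z\backslash\cZ\to Z$ is injective off a set of measure zero, and
\[
[\Theta:\Gamma_Z]\,{\rm vol}(U)\le{\rm vol}(Z)
\]
for the invariant K\"ahler metric. The right side is finite, since by the Schwarz lemma this metric has at most Poincar\'e growth on a smooth compactification of the smooth locus of $Z$ with normal crossings boundary. So the index is finite.

Next we show that $B_0=\{g\in G(\IQ_p);\ Z\subset T_g(Z)\}$ is bounded. If $g\in B_0$, then $\cZ$ is covered by the countably many translates $\gamma\cZ$ with $\gamma\in G(\IQ)\cap aKg^{-1}Ka^{-1}$. By Baire's theorem one of them equals $\cZ$. So $\Theta$ meets $aKg^{-1}Ka^{-1}$. As $[\Theta:\Gamma_Z]$ is finite, this leaves finitely many possibilities for $K_pgK_p$.

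Finally, suppose that $\sigma Z\subset T_g(Z)$. The right side is the union of the images of $\cZ\times\{a\kappa g\}$ for finitely many $\kappa\in K_p$. Each of them is an irreducible closed subvariety of dimension $\dim Z$. So $\sigma Z$ is the image of $\cZ\times\{a'\}$ for some $a'=a\kappa g$. Let $\gamma\in\Gamma_Z$ and $u=(a'_p)^{-1}\gamma a'_p$. Then $[h,a']=[\gamma h,a'u]$ for all $h\in\cZ$, and so $\sigma Z\subset T_u(\sigma Z)$. Since $T_u$ is defined over $F$ we get $u\in B_0$. Thus
\[
(a'_p)^{-1}\Gamma_Z\,a'_p\subset B_0.
\]
By Zariski density $\Gamma_Z$ spans $\prod\End(\mathfrak{s})$, where $\mathfrak{s}$ runs over the simple ideals of $\fg\otimes\Qpbar$. So conjugation by $a'_p$ is bounded on each $\End(\mathfrak{s})$, independently of $g$ and $\sigma$. As $a'_p$ has determinant $1$ on each $\mathfrak{s}$, it lies in a bounded set. Hence so does $g$.
\end{proof}

\section{Limits of Special Points}\label{sec:limits}

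Let $R$ be the ring of bounded sequences in $\IC_p$, where we identify two sequences if almost all their terms agree. It is a valuation ring that contains $\IC_p$, and its fraction field is algebraically closed. Let $Y$ be a quasi-projective variety over $\IC_p$. A point $x\in Y(R)$ is a sequence $(x_n)$ in $Y(\IC_p)$ that stays away from the boundary of $Y$, up to the same identification. We call such sequences \emph{bounded}. A bounded sequence converges if and only if its reduction modulo the maximal ideal of $R$ is a $\IC_p$-point.

Given real numbers $0<\delta_n\le1/p$, we define the prime ideal
\[
\fp=\{(a_n)\in R;\ \text{for each $i\ge1$ we have $|a_n|\le\delta_n^i$ for almost all $n$}\}.
\]
For $x,y\in Y(R)$ we write $x\equiv y$ if they agree in $Y(R/\fp)$. This means that for each $i$ we have $d(x_n,y_n)\le\delta_n^i$ for almost all $n$.

\begin{lemma}\label{lem:lift}
Let $\pi:Y'\to Y$ be a finite morphism.
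\begin{enumerate}
\item[(i)] A sequence in $Y'(\IC_p)$ is bounded, respectively convergent, if its image is.
\item[(ii)] If $x\in Y(R)$ lies in $\pi(Y')$ modulo $\fp$, then $x\equiv\pi(x')$ for some $x'\in Y'(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the valuative criterion of properness and the finiteness of the fibers. For (ii), note that the localization $R_\fp$ is henselian and that its residue field $\Omega$ is algebraically closed of characteristic $0$. So $R_\fp\to\Omega$ has a section over $\IC_p$. We lift the reduction of $x$ to $Y'(\Omega)$ and use the section to obtain $x'\in Y'(R_\fp)$. Then $\pi(x')$ and $x$ agree modulo $\fp R_\fp=\fp$. Hence $\pi(x')\in Y(R)$, and $x'\in Y'(R)$ by (i).
\end{proof}

To prove both parts of Theorem \ref{thm:main} at once, we work in one of the following two settings.
\begin{enumerate}
\item[(a)] We put $k=\IC_p$ and $\delta_n=1/p$ for all $n$.
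\item[(b)] We put $k=\Qpbar$, and the $\delta_n$ are arbitrary.
\end{enumerate}
Suppose that $Y$ is defined over $k$ and $x\in Y(R)$. We let $Z(x)$ denote the smallest closed subvariety of $Y$ over $k$ that contains $x$ modulo $\fp$. It is irreducible because $\fp$ is prime. If $\pi$ is a morphism over $k$, then $Z(\pi(x))$ is the Zariski closure of $\pi(Z(x))$.

\begin{proposition}\label{prop:converge}
Let $x$ be a bounded sequence of special points of $\Sh$. If $Z(x)$ is Hodge generic and has neither full nor constant factors, then $x$ converges.
\end{proposition}
\begin{proof}
We apply Proposition \ref{prop:galois} to the bounded set $B$ that Proposition \ref{prop:hecke} attaches to $Z(x)$. In the first alternative $x$ converges by local compactness. We must exclude the second.

In that case $x'=(\sigma_nx_n)$ is bounded and $Z(x')\subset T_g(Z(x))$. Let $\sigma$ be the limit of the $\sigma_n$ in the compact group $\Gal(\Qpbar/F)$. We embed $\Sh$ in a projective space over $F$ and scale coordinates to have norm $1$. For a form $f$ with coefficients in $k$ we have
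\[
|(\sigma f)(\sigma_nx_n)|=|(\sigma_n^{-1}\sigma f)(x_n)|.
\]
The coefficients of $\sigma_n^{-1}\sigma f-f$ tend to $0$ in setting (a) and vanish for almost all $n$ in setting (b). So they lie in $\fp$ in either setting. Therefore $\sigma Z(x)=Z(x')\subset T_g(Z(x))$, which contradicts $g\notin B$.
\end{proof}

\section{A Review of Crystalline Deformation Theory}\label{sec:review}

From now on $(G,\fX)$ is a subdatum of the Siegel datum attached to $V=\IQ^{2g}$. Let $\Gamma$ be an arithmetic subgroup of $G^{\rm der}(\IQ)$ that preserves a component $\fX^+$ and lies in the principal congruence subgroup of level $\ell$ of ${\rm Sp}_{2g}(\IZ)$. We call $S=\Gamma\backslash\fX^+$ a \emph{Hodge variety}. It is smooth, it is defined over $\Qbar$, and it has a finite unramified morphism to $\Ag$. Each special subvariety of $S$ is the image of a Hodge variety attached to a subdatum. Each variety in Theorem \ref{thm:main} is the image of a Hodge variety under a finite morphism, and a point is special if and only if its image is.

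Let $S$ be a Hodge variety and let $\Lambda\subset S(\IC_p)$ be the $p$-adic closure of its set of special points. We call $z\in S(\IC_p)$ \emph{integral} if the corresponding abelian variety $A_z$ has good reduction. The integral points form a bounded set. It contains the special points \cite{ST}.

For integral $z$, let $\cH_z$ be the first de Rham homology of $A_z$ over $\Op$. Its Hodge filtration is a direct summand $\Fil_z$ of rank $g$. The lattice $\cH_z$ defines a norm $|\cdot|$ on all tensor spaces of $\cH_z[1/p]$ and a distance $d$ on its Grassmannian.

Suppose in addition that $z\in S(\Qpbar)$. Let $L_z$ be the $p$-adic Tate module of $A_z$. Let $\overline A_z$ be the reduction over $\overline{\mathbf F}_p$, and let $D_z$ be its rational covariant Dieudonn\'e module with Frobenius $\varphi$. Then $\cH_z[1/p]=D_z\otimes\IC_p$ by \cite{BO}. We use tensor constructions of the form
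\[
W(\cdot)=\bigoplus_{i=1}^r\End(\cdot)^{\otimes m_i}.
\]
A \emph{Tate tensor} is an element of $W(D_z)$ that is fixed by $\varphi$ and by the Frobenius endomorphism of a model of $\overline A_z$ over some finite field. The Tate tensors form a finite-dimensional $\IQ_p$-vector space. By Tate's theorem \cite{WM}, those in $\End(D_z)$ are the elements of $\End(\overline A_z)\otimes\IQ_p$.

A $G$-invariant tensor in $W(V)$ defines a Hodge class on every $A_z$. Its \'etale realization lies in $W(L_z)[1/p]$, with a denominator that is bounded independently of $z$. Its de Rham realization is a horizontal algebraic section of a vector bundle on $S$, so its norm is bounded on the integral points. By the theorem of Blasius and Wintenberger, see \cite{Blasius} and Section 5.6 \cite{MoonenModels}, the two realizations correspond under the $p$-adic comparison isomorphism. In particular, the de Rham realization is a Tate tensor.

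Let $G_z\subset{\rm GL}(\cH_z[1/p])$ be the group that fixes the de Rham realizations of all $G$-invariant tensors. It is isomorphic to $G_{\IC_p}$. Let $\fg_z$ be its Lie algebra and let $\li_z$ be the space of Tate tensors in $\fg_z$.

\begin{theorem}[Kisin-Madapusi Pera-Shin]\label{thm:kms}
For each integral $z\in S(\Qpbar)$ there is a connected reductive $\IQ$-subgroup $I_z$ of the unit group of $\End(\overline A_z)\otimes\IQ$ with $\Lie(I_z)\otimes\IQ_p=\li_z$.
\end{theorem}
\begin{proof}
This follows from the crystalline case of Theorem 6 \cite{KMS} on passing to identity components.
\end{proof}

Let $x$ be special. The Mumford-Tate group of $A_x$ is a torus of quasi-isogenies of $A_x$ that fixes all Hodge classes, so it lies in $I_x$. We let $\IT_x\subset I_{x,\IQ_p}$ be the smallest $\IQ_p$-torus through which the Hodge cocharacter $\mu_x$ factors. This cocharacter has weights $0$ and $1$ on $\cH_x[1/p]$, and $\Fil_x$ spans the space of weight $0$.

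\begin{lemma}\label{lem:chart}
There are $c\ge1$ and $\rho,\rho_0\in(0,|p|^2]$ such that the following holds for all integral $z\in S(\Qpbar)$.
\begin{enumerate}
\item[(i)] If $y\in S(\IC_p)$ and $d(y,z)\le\rho$, then $y$ is integral and $A_y\equiv A_z$ modulo $p^2$. The resulting identification $\cH_y=\cH_z$ respects the realizations of the $G$-invariant tensors, and
\[
c^{-1}d(y,z)\le d(\Fil_y,\Fil_z)\le c\,d(y,z).
\]
\item[(ii)] If $j\in G_z(\IC_p)$ and $|j-1|\le\rho_0$, then there is a unique point $j\cdot z$ within distance $\rho$ of $z$ whose Hodge filtration is $j\Fil_z$. The map $Y\mapsto\exp(Y)\cdot z$ is rigid analytic on the ball $|Y|\le\rho_0$ of $\fg_z$, and it is defined over a finite extension of $\IQ_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the integral points of $\Ag$ we may measure distances by congruences. By the theorems of Serre-Tate and Grothendieck-Messing \cite{Messing}, the map $y\mapsto\Fil_y$ is an isometric isomorphism from the ball of radius $|p|^2$ in $\Ag$ onto the ball of the same radius in the Lagrangian Grassmannian of $\cH_z$. The identification $\cH_y=\cH_z$ is parallel transport for the Gauss-Manin connection.

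The variety $S$ is smooth and $S\to\Ag$ is unramified. We apply the implicit function theorem, whose constants are uniform on bounded sets. It gives $\rho_0$ independent of $z$ and a polydisc $U_z\subset S$ which contains a ball of uniform radius around $z$. This polydisc maps isomorphically, with uniform Lipschitz constants in both directions, onto a closed analytic submanifold of the ball of radius $\rho_0$ around $\Fil_z$. Horizontal sections are constant on $U_z$, and (i) follows.

The complex uniformization of $S$ shows that this submanifold and the orbit $G_z\Fil_z$ have the same formal germ at $\Fil_z$. By the identity theorem the submanifold contains $\exp(Y)\Fil_z$ for all $Y\in\fg_z$ with $|Y|\le\rho_0$. This gives (ii) after decreasing $\rho_0$.
\end{proof}

The next lemma is the usual approximation step in the construction of CM lifts, cf.\ \cite{KMS}.

\begin{lemma}\label{lem:density}
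Let $z\in S(\Qpbar)$ be integral. Suppose that $\Fil_z$ spans a weight space of a geometric cocharacter of a torus $\IT\subset I_{z,\IQ_p}$. Then there are $j\in I_z(\IQ_p)$ arbitrarily close to $1$ such that $j\cdot z$ is special.
\end{lemma}
\begin{proof}
We may assume that $\IT$ is a maximal torus. Let $Y\in\Lie\IT$ be regular. The map $I_z(\IQ_p)\times\Lie\IT\to\li_z$ given by conjugation is a submersion at $(1,Y)$, and $\Lie I_z$ is dense in $\li_z$. So there are $j$ arbitrarily close to $1$ such that $j\IT j^{-1}$ is the connected centralizer of an element of $\Lie I_z$. This torus is then defined over $\IQ$. By Tate's theorem it lies in the unit group of a commutative semisimple subalgebra $E\subset\End(\overline A_z)\otimes\IQ$ of dimension $2g$. The algebra $E$ commutes with $j\IT j^{-1}$, so it preserves $j\Fil_z[1/p]$. By Grothendieck-Messing theory it lifts to $\End(A_{j\cdot z})\otimes\IQ$. Hence $j\cdot z$ is special.
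\end{proof}

\section{A Uniform Estimate for CM Periods}\label{sec:periods}

For a special point $x$, let $e_x$ denote the projector onto the invariants in any representation of $\IT_x$. On $W(D_x)$ it is a $\IQ_p$-linear combination of elements of $\IT_x(\IQ_p)$, so it preserves Tate tensors. The following proposition says that a Hodge class at a point near $x$ is almost $\IT_x$-invariant.

\begin{proposition}\label{prop:periods}
There is a constant $c$, depending only on $p$, $g$, and $W$, with the following property. Let $x,z\in\Ag(\Qpbar)$ be integral points that are congruent modulo $p^N$ with $N\ge2$, and suppose that $x$ is special. Let $s\in W(D_z)=W(D_x)$ correspond to an element of $W(L_z)$ under the comparison isomorphism of $A_z$. Then
\[
|s-e_xs|\le c\,|p|^N.
\]
\end{proposition}
\begin{proof}
We use Fontaine's rings $A_{\rm inf}\subset\Acris\subset\BdR^+$, the map $\theta:\BdR^+\to\IC_p$, and the period $t$, see \cite{Fontaine}. Put $\tau=pt$, so that $\Bcris=\Acris[1/\tau]$. We need two facts. The first is part of the fundamental exact sequence,
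\begin{equation}\label{eq:fund}
\Bcris^{\varphi=1}\cap\BdR^+=\IQ_p.
\end{equation}
The second is that for each $i\ge0$
\begin{equation}\label{eq:theta}
\theta\text{ is bounded on }\tau^{-i}\Acris\cap\BdR^+.
\end{equation}
Indeed, let $\xi$ generate the kernel of $\theta$ on $A_{\rm inf}$. Then $i!\,\Acris\subset A_{\rm inf}+\xi^{i+1}\BdR^+$ and $A_{\rm inf}\cap\xi^i\BdR^+=\xi^iA_{\rm inf}$. Moreover, $\tau/\xi$ is a unit of $\BdR^+$.

Write $D=D_x=D_z$ and $\cH=\cH_x=\cH_z$. Let $M$ be the value on $\Acris$ of the covariant Dieudonn\'e crystal of the common reduction of $A_x$ and $A_z$ modulo $p$. It is a free module with $M\otimes_\theta\Op=\cH$ and $M[1/p]=D\otimes\Acris[1/p]$. For $y\in\{x,z\}$, Faltings's integral comparison theorem, Theorem 7 \cite{Faltings}, gives
\begin{gather}
\tau M\subset L_y\otimes\Acris\subset M,\label{eq:faltings}\\
L_y\otimes\BdR^+=\{v\in M\otimes\BdR^+;\ \theta(v)\in\Fil_y[1/p]\}.\label{eq:filtered}
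\end{gather}
The induced identification $W(L_y)\otimes\Bcris=W(D)\otimes\Bcris$ respects $\varphi$ and the Galois action. In particular, $\varphi(s)=s$. With $m=\max m_i$, the inclusions (\ref{eq:faltings}) imply
\begin{equation}\label{eq:W}
W(L_y)\subset\tau^{-m}W(M)\quad\text{and}\quad W(M)\subset W(L_y)\otimes\tau^{-m}\Acris.
\end{equation}

\emph{The polar part of $s$ at $x$ is small.} The filtrations $\Fil_x$ and $\Fil_z$ agree modulo $p^N$. So there is $u\in1+p^N\End(M)$ with $\theta(u)\Fil_x=\Fil_z$. By (\ref{eq:filtered}) we have $u^{-1}s\in W(L_x)\otimes\BdR^+$. By (\ref{eq:W}) for $z$ we have $s-u^{-1}s\in p^N\tau^{-m}W(M)$. Using (\ref{eq:W}) for $x$ we find
\begin{equation}\label{eq:polar}
s\in W(L_x)\otimes\bigl(\BdR^++p^N\tau^{-2m}\Acris\bigr).
\end{equation}

\emph{The periods lie in one of finitely many spaces.} Let $U\subset\Bcris^{\varphi=1}$ be the $\IQ_p$-span of the periods $\langle s',w\rangle$ with $s'\in(1-e_x)W(D)^{\varphi=1}$ and $w\in W(L_x)^\vee$. It has finite dimension.

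Choose a commutative semisimple subalgebra $E\subset\End(A_x)\otimes\IQ$ of dimension $2g$. The space $U$ depends only on the isogeny class of $A_x[p^\infty]$ over $\Op$ together with its action of $E\otimes\IQ_p$. By Theorem B \cite{SW} this class is determined by $L_x[1/p]$ and its Hodge-Tate filtration. The former is free of rank one over the \'etale algebra $E\otimes\IQ_p$, and the latter is given by a set of homomorphisms $E\otimes\IQ_p\to\IC_p$. Since $\IQ_p$ has only finitely many extensions of bounded degree, only finitely many spaces $U$ occur as $x$ varies.

Let $J$ be the inertia group of a finite extension of $\IQ_p$ over which $A_x$ and its endomorphisms are defined and over which $A_x$ has good reduction. By the theory of complex multiplication \cite{ST}, $J$ acts on $L_x$ through the norm of $\mu_x$. So its image is a Zariski dense subgroup of $\IT_x$. It acts trivially on $D$. This has two consequences. First, the coordinates of $e_xs$ in a basis of $W(L_x)$ are $J$-invariant, and hence lie in $\BdR^+$. Second, $U$ is a quotient of a semisimple $J$-module without trivial constituent, and hence $U\cap\IQ_p=0$. By (\ref{eq:fund}) we get $U\cap\BdR^+=0$.

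\emph{On $U$ the polar part controls the size.} Consider the $\IZ_p$-module
\[
U_0=U\cap\bigl(\BdR^++\tau^{-2m}\Acris\bigr).
\]
Let $\beta\in U$ be non-zero. It has a pole of some order $i\ge1$. If $p^{-n}\beta\in U_0$, then $p^{-n}\theta(t^i\beta)$ is a value of $\theta$ on $\tau^{-2m}\Acris\cap\BdR^+$. By (\ref{eq:theta}) this is impossible for large $n$. So $U_0$ contains no $\IQ_p$-line and is therefore finitely generated. Thus $U_0\subset\tau^{-m'}\Acris$ for some $m'$. We may take the same $m'$ for all the spaces $U$ that occur.

By (\ref{eq:polar}) and the previous step, the coordinates of $s-e_xs$ in a basis of $W(L_x)$ lie in $p^NU_0$. So (\ref{eq:W}) gives
\[
p^{-N}(s-e_xs)\in\tau^{-m-m'}W(M).
\]
This element also lies in $W(D)\subset W(M)\otimes\BdR^+$. We apply $\theta$ to its coordinates in a basis of $W(M)$ and conclude by (\ref{eq:theta}).
\end{proof}

\section{Moving onto a Special Subvariety}\label{sec:special}

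Let $S$ be a Hodge variety. Let $\iota:S'\to S$ be the natural finite morphism from a Hodge variety attached to a subdatum with group $H\subset G$.

\begin{proposition}\label{prop:special}
There are $c,\epsilon_0>0$ with the following property. Let $x\in S$ be special, let $z\in S'(\Qpbar)$, and suppose that $\epsilon=d(x,\iota(z))\le\epsilon_0$. Then there is $j\in I_x(\IQ_p)$ with $|j-1|\le c\epsilon$ such that $j\cdot x$ is a special point of $\iota(S')$.
\end{proposition}
\begin{proof}
We may assume $\epsilon>0$. All implicit constants depend only on $S$ and $S'$, and $\epsilon_0$ is taken small in terms of them.

The group $H$ is reductive and contains the scalars. So it is the stabilizer in ${\rm GL}(V)$ of a tensor $s$ in some $W(V)$, by Proposition 3.1 \cite{DeligneHodge}. We scale $s$ so that its \'etale realizations are integral. Choose an $H$-stable decomposition
\[
\End(V)=\fh\oplus\fm\oplus\fn\quad\text{with}\quad\fh=\Lie H\quad\text{and}\quad\fh\oplus\fm=\Lie G.
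\]
The map $Y\mapsto Ys$ is injective on $\fm\oplus\fn$. Let $\tilde q:W(V)\to\fm\oplus\fn$ be an $H$-equivariant left inverse and let $q$ be its $\fm$-component.

All these objects are given by $H$-invariant tensors. We use the same letters for their de Rham realizations at $z$, which are Tate tensors of norm $O(1)$. Lemma \ref{lem:chart} identifies $\cH_z$ with $\cH_x$ and $\fh\oplus\fm$ with $\fg_x$. By Proposition \ref{prop:periods} the $\IT_x$-invariant Tate tensor $s_0=e_xs$ satisfies $|s-s_0|=O(\epsilon)$.

\emph{Conjugating $\IT_x$ into $H_z$.} This step is a quantitative form of Luna's slice argument. For a small Tate tensor $Y\in\fm$ put
\begin{align*}
\Psi(Y)&=Y+q(\exp(-Y)s_0-s)\\
&=q(s_0-s)+q\bigl((\exp(-Y)-1)(s_0-s)\bigr)+q\bigl(\exp(-Y)s-s+Ys\bigr).
\end{align*}
This is again a Tate tensor in $\fm$. The second expression shows that $\Psi$ maps a ball of radius $O(\epsilon)$ to itself and has Lipschitz constant $O(\epsilon)$ there. The Tate tensors form a complete space, so $\Psi$ has a fixed point $Y\in\li_x$ with $|Y|=O(\epsilon)$. The tensor $w=\exp(-Y)s_0$ satisfies
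\[
q(w-s)=0\quad\text{and}\quad|w-s|=O(\epsilon).
\]
It is fixed by the torus $\IT'=\exp(-Y)\IT_x\exp(Y)\subset I_{x,\IQ_p}$. Write an element of $\Lie\IT'$ as $Y_\fh+Y_\fm$ according to the decomposition of $\fg_x$. Then
\[
0=q((Y_\fh+Y_\fm)w)=[Y_\fh,q(w-s)]+Y_\fm+q(Y_\fm(w-s))=Y_\fm+O(\epsilon|Y_\fm|).
\]
Hence $Y_\fm=0$, and so $\IT'_{\IC_p}\subset H_z$.

\emph{Finding a point of $S'$.} Call a direct summand $\cF\subset\cH_z$ of rank $g$ \emph{adapted} if it spans the weight $0$ space of a cocharacter of $H_z$ with weights $0$ and $1$. In any tensor space let $\cF^0$ denote the sum of the spaces of weight at most $0$. It depends only on $\cF$, and $\cF^0\End$ is the stabilizer of $\cF[1/p]$. If $\cF$ is adapted, then $s\in\cF^0W$ and $\tilde q(\cF^0W)\subset\cF^0\End$.

Let $\cF$ and $\cF'$ be adapted and at a small distance $\eta$. Write $\cF'=\exp(P)\cF$ with $P\in\End(\cH_z)$ and $|P|=\eta$. Both $s$ and $\exp(-P)s$ lie in $\cF^0W$, so $Ps\in\cF^0W+O(\eta^2)$. On applying $\tilde q$ we obtain $P-P_\fh\in\cF^0\End+O(\eta^2)$, where $P_\fh=O(\eta)$ is the $\fh$-component of $P$. So $\exp(P_\fh)\cF$ is adapted and at distance $O(\eta^2)$ from $\cF'$. Iterating gives $h\in H_z(\IC_p)$ with $\cF'=h\cF$ and $|h-1|=O(\eta)$.

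We apply this to $\cF=\Fil_z$ and $\cF'=\exp(-Y)\Fil_x$. The first is adapted by the Hodge cocharacter of $z$, and the second by a cocharacter of $\IT'$. Their distance is $O(\epsilon)$. Lemma \ref{lem:chart} for $S'$ gives a point $z'=h\cdot z$ of $S'$. The points $\iota(z')$ and $\exp(-Y)\cdot x$ are near $x$ and have the same Hodge filtration, so they coincide. In particular, $z'\in S'(\Qpbar)$.

\emph{Making the point special.} The Lie algebra of $\IT'$ consists of Tate tensors in $\fh$. So $\IT'\subset I_{z',\IQ_p}\subset I_{x,\IQ_p}$, where $I_{z'}$ is formed with respect to $S'$. Lemma \ref{lem:density} for $S'$ gives $j'\in I_{z'}(\IQ_p)$ with $|j'-1|\le\epsilon$ such that $j'\cdot z'$ is special. We take $j=j'\exp(-Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Write $X=\iota(S')$. Since $d\le1$ and $X$ contains a CM point, we may assume $0<\dist(x,X)\le\epsilon_0/2$. As $S'(\Qpbar)$ is dense in $S'(\IC_p)$, there is $z\in S'(\Qpbar)$ with $d(x,\iota(z))\le2\dist(x,X)$. Now apply Proposition \ref{prop:special} and Lemma \ref{lem:chart}(i).
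\end{proof}

The case of the diagonal describes $\Lambda$ within a radius that does not depend on the center. For $Y(1)$ the sets that appear here were studied in \cite{HMR}. Let $\li_x^\circ$ denote the $\IZ_p$-lattice $\{Y\in\li_x;\ |Y|\le\rho_0\}$.

\begin{proposition}\label{prop:leaf}
There is $\rho_1>0$ such that every special point $x\in S$ satisfies
\[
\{y\in\Lambda;\ d(x,y)\le\rho_1\}\subset\exp(\li_x^\circ)\cdot x\subset\Lambda.
\]
\end{proposition}
\begin{proof}
Let $Y\in\li_x^\circ$. Lemma \ref{lem:density} applies to the point $\exp(Y)\cdot x$ and the torus $\exp(Y)\IT_x\exp(-Y)$. This proves the second inclusion.

The set in the middle is compact and the ball of radius $\rho_1$ is open. So it suffices to prove the first inclusion for special $y$. Consider the pairs in $G\times G$ with equal similitude factors. The identity component of this group acts on $V\oplus V$ and makes $S\times S$ a Hodge variety, in which the diagonal comes from a subdatum. We apply Proposition \ref{prop:special} to the diagonal and the special point $(x,y)$. It gives Tate tensors $j_1\in G_x(\IC_p)$ and $j_2\in G_y(\IC_p)$ within $O(d(x,y))$ of $1$ such that $j_1\cdot x=j_2\cdot y$. Under the identification $\cH_y=\cH_x$ we get $\Fil_y=j_2^{-1}j_1\Fil_x$. If $\rho_1$ is small enough, then $Y=\log(j_2^{-1}j_1)$ lies in $\li_x^\circ$ and $y=\exp(Y)\cdot x$.
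\end{proof}

\begin{lemma}\label{lem:boundary}
Let $X\subset S$ be a closed subvariety over $\IC_p$ and let $x\notin X(\IC_p)$ be special. If $y\in X(\IC_p)\cap\Lambda$ and $d(x,y)\le\rho_1$, then $y\in\partial X$.
\end{lemma}
\begin{proof}
Write $y=\exp(Y)\cdot x$ with $Y\in\li_x^\circ$. The map $\gamma(v)=\exp(vY)\cdot x$ is analytic on the closed unit disc, and $\gamma(0)\notin X$. So $\gamma^{-1}(X)$ is finite. As $\gamma(\IZ_p)\subset\Lambda$, the point $y=\gamma(1)$ is a limit of points of $\Lambda\smallsetminus X$. Each of these is a limit of special points outside $X$.
\end{proof}

\section{Approaching an Arbitrary Subvariety}\label{sec:general}

We need the \L ojasiewicz inequality for $p$-adic analytic functions, see \cite{Schappacher} or Section 3 \cite{DvdD}. Let $f_1,\dots,f_r$ be power series over $\IQ_p$ that converge on the closed unit polydisc, and let $\Sigma$ be their set of common zeros in $\IZ_p^m$. Then there are $c,\lambda>0$ with
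\begin{equation}\label{eq:loj}
\max_i|f_i(v)|\ge c\,\dist(v,\Sigma)^\lambda\quad\text{for all }v\in\IZ_p^m.
\end{equation}
The same holds for coefficients in a finite extension of $\IQ_p$, as one sees by expanding them in a basis.

We return to the settings (a) and (b) of Section \ref{sec:limits}. A sequence of special points of a Hodge variety is always bounded.

\begin{proposition}\label{prop:final}
Let $x$ be a sequence of special points of a Hodge variety $S$. There is a sequence $y\equiv x$ with $y_n\in Z(x)(\IC_p)\cap\Lambda$ for almost all $n$.
\end{proposition}
\begin{proof}
Suppose first that $x$ converges. In setting (a) the variety $Z(x)$ is the limit point, and we let $y$ be constant. In setting (b) we fix a special point $x_0$ within $\rho_1$ of the limit. By Proposition \ref{prop:leaf} we have $x_n=\exp(Y_n)\cdot x_0$ with $Y_n\in\li_{x_0}^\circ\cong\IZ_p^m$ for almost all $n$. By Lemma \ref{lem:chart}(ii) the equations of $Z(x)$ pull back to convergent power series on $\IZ_p^m$ with coefficients in a finite extension of $\IQ_p$. Their values at $(Y_n)$ lie in $\fp$. By (\ref{eq:loj}) they have common zeros $Y'_n\in\li_{x_0}^\circ$ with $(Y'_n)\equiv(Y_n)$. The points $y_n=\exp(Y'_n)\cdot x_0$ are as required.

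Now let $x$ be arbitrary. Write the smallest special subvariety containing $Z(x)$ as $\iota(S')$. By Lemma \ref{lem:lift}(ii) there is $z\in S'(R)$ with $\iota(z)\equiv x$. After a small perturbation we have $z_n\in S'(\Qpbar)$. Proposition \ref{prop:special} then gives a sequence $x'$ of special points of $S'$ with $\iota(x')\equiv x$. We have $\iota(Z(x'))=Z(x)$, so it suffices to prove the proposition for $x'$. Hence we may assume that $Z(x)$ is Hodge generic in $S$.

For the same reason we may decrease $\Gamma$ and lift $x$. So we may assume that $S$ is a product indexed by the $\IQ$-simple factors of $G^{\rm ad}$, and that each factor is a finite cover of a component of a Shimura variety as in Section \ref{sec:galois}. A point of $S$ is special if and only if all its coordinates are. Thus $\Lambda$ is the product of the corresponding sets for the factors.

We group the factors as $S=S_1\times S_2\times S_3$. Here $S_1$ collects the full factors of $Z(x)$ and $S_3$ the constant ones. Write $x=(x^{(1)},x^{(2)},x^{(3)})$. Then
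\[
Z(x)=S_1\times Z(x^{(2)})\times Z(x^{(3)}).
\]
The variety $Z(x^{(3)})$ is a point, so $x^{(3)}$ converges. The variety $Z(x^{(2)})$ is Hodge generic in $S_2$ and has neither full nor constant factors. So $x^{(2)}$ converges by Proposition \ref{prop:converge} and Lemma \ref{lem:lift}(i).

Fix a special point $a\in S_1$. Then $(a,x^{(2)},x^{(3)})$ is a convergent sequence of special points of $S$. By the first part of the proof it is congruent to a sequence $(a,y^{(2)},y^{(3)})$ of points of $\Lambda$ that lie on $\{a\}\times Z(x^{(2)})\times Z(x^{(3)})$. We take $y=(x^{(1)},y^{(2)},y^{(3)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (i) fails, then there are $\eta>0$ and special points $x_n\notin X$ with $\dist(x_n,\partial X)\ge\eta$ and $\dist(x_n,X)<p^{-n}$. In this case we use setting (a). If (ii) fails, then for each $n$ there is a special point $x_n\notin X$ with
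\[
\dist(x_n,X)<\delta_n^{\,n}\quad\text{where}\quad\delta_n=\dist(x_n,\partial X)/p.
\]
In this case we use setting (b) with these $\delta_n$. In both cases $Z(x)\subset X$, and no sequence in $\partial X$ is congruent to $x$.

Let $\pi:S'\to S$ be a finite surjection from a Hodge variety as in Section \ref{sec:review}, and put $X'=\pi^{-1}(X)$. We lift $x$ to a sequence $x'$ of special points of $S'$. Then $x'_n\notin X'$ and $Z(x')\subset X'$. Proposition \ref{prop:final} gives $y'\equiv x'$ with $y'_n\in X'(\IC_p)\cap\Lambda$ for almost all $n$. By Lemma \ref{lem:boundary} almost all $y'_n$ lie in $\partial X'$. But $\pi(\partial X')\subset\partial X$ and $\pi(y')\equiv x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (i) the condition $\partial X=\emptyset$ is clearly necessary. It is sufficient by Theorem \ref{thm:main}(i) with $\eta=1$.

For (ii) we choose $\pi:S'\to S$ so that the abelian scheme over $S'$ is the product of those attached to the factors of $S$. Put $X'=\pi^{-1}(X)$. Let $x'\notin X'$ lie above an ordinary CM point. The Serre-Tate parameter of $A_{x'}$ has finite order \cite{dJN}. So every endomorphism of $\overline A_{x'}$ lifts up to isogeny, and $\li_{x'}$ preserves $\Fil_{x'}[1/p]$. By Proposition \ref{prop:leaf} no other point of $\Lambda$ is within $\rho_1$ of $x'$. Hence $\dist(x',X'(\IC_p)\cap\Lambda)\ge\rho_1$.

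Suppose that the images of a sequence $x'$ of such points approach $X$. Then $Z(x')\subset X'$ in setting (a), and this contradicts Proposition \ref{prop:final}.
\end{proof}

\appendix
\section{Two Supersingular Examples}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $x_0$ be a singular modulus with supersingular reduction. Let $C$ be the set of limits of singular moduli in a small disc around $x_0$. We claim that $C$ is a compact subset of a finite extension $F$ of $\IQ_p$ and that it has no isolated points, cf.\ \cite{HMR}.

The first assertion follows from Proposition \ref{prop:leaf} and Lemma \ref{lem:chart}(ii), applied at the finitely many points of $\mathcal{A}_1$ above $x_0$. If $x\in\mathcal{A}_1$ is special and supersingular, then $\li_x$ is a quaternion algebra and preserves no line in $\cH_x[1/p]$. So $x$ is not isolated in $\Lambda$ by Proposition \ref{prop:leaf}. This gives the second assertion.

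To prove (i), choose an algebraic integer $\alpha\notin F$ and an integer $m\ge1$. Let $X$ be the curve
\[
X_2-x_0=\alpha(X_1-x_0)^m.
\]
It meets $C\times C$ only in $(x_0,x_0)$. Let $x\ne x_0$ be a singular modulus close to $x_0$. The special point $(x,x_0)$ is at distance $|x-x_0|$ from $\partial X$ and at distance at most $|x-x_0|^m$ from $X$. Letting $x$ tend to $x_0$ shows that $\lambda\ge m$.

To prove (ii), let $\Sigma$ be a finite set of singular moduli. Consider the $y\in C\smallsetminus\Sigma$ with $|x-y|<\psi(x)$ for some singular modulus $x\notin\Sigma$. They form a dense open subset of $C$. There are countably many $\Sigma$, so by Baire's theorem these subsets have a common point $y$. This point is as required.
\end{proof}

\end{document}
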